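# On the least non-residue and extreme values of $L$-functions over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Riemann hypothesis for curves shows that a quadratic extension of genus $g$ of a fixed global function field has an inert place of degree at most $2\log_q g+O(1)$, the analog of Ankeny's bound for the least quadratic non-residue. In characteristic two we replace the coefficient $2$ by $1+o(1)$, which is best possible. In every characteristic we replace it by $3/2+o(1)$, and we prove the same for the least non-split place in a separable extension of any degree. We also lower the constant $2$ in Littlewood's bounds for quadratic $L$-functions at $s=1$ to $6^{1/3}$.

## Introduction

Two of the best known consequences of the generalized Riemann hypothesis concern a single quadratic character $\chi$ of conductor $D$. Ankeny [1] showed that there is a prime $\ll(\log D)^2$ at which $\chi=-1$. Littlewood [9] showed that $L(1,\chi)\le(2+o(1))e^\gamma\log\log D$. The number 2 has the same origin in both: the hypothesis gives cancellation in a sum over primes only when the sum is longer than $(\log D)^2$. In both cases the truth is expected to be 1; see [2], [11] and [12]. For the least non-residue this was recently deduced from a further hypothesis on the pair correlation of zeros [7].

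Over a function field the Riemann hypothesis is Weil's theorem, so both bounds hold unconditionally, and one meets the same number 2. Thunder [16] estimated averages of products and quotients of $L$-functions over all quadratic extensions of a given function field, in any characteristic. These averages describe the splitting of small places, and the size of the class number, in a typical extension. Here we ask what is true for every extension, and we show that one can go past the Riemann hypothesis.

We need some notation to state the results. Throughout, $K$ is a global function field of characteristic $p$ with field of constants $\mathbb F_q$, genus $g_K$, class number $J_K$ and zeta function $\zeta_K$. The numerator of $\zeta_K(s)$ is $L_K(q^{-s})$. By an *extension* of $K$ we mean a finite separable extension with the same field of constants. For a quadratic extension $F$ we set $\chi(F/v)=1,-1,0$ according as the place $v$ is split, inert or ramified, and as in [16] we write
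$$L_F^*(q^{-s})=\frac{L_F(q^{-s})}{L_K(q^{-s})}=\prod_v\big(1-\chi(F/v)q^{-s\deg v}\big)^{-1}.$$
All implicit constants depend only on $K$.

**Theorem 1.** *Suppose $h\ge3$, $F$ is a cyclic extension of $K$ of degree $p$ with $g_F\le h$, and $\mathfrak M$ is an effective divisor of $K$ of degree at most $h$. Then there are two places of $K$ outside the support of $\mathfrak M$, unramified in $F$, with different Frobenius automorphisms and with degree at most*
$$\log_qh+O\big(\sqrt{\log h\,\log\log h}\big).$$
*In particular, if $q$ is even, every quadratic extension of genus at most $h$ has both an inert place and a split place within this bound.*

*On the other hand, there are infinitely many cyclic extensions $F$ of degree $p$ in which every place of degree at most $\log_qg_F+\log_q\log g_F-O(1)$ splits completely.*

**Theorem 2.** *Suppose $h\ge3$, $F$ is an extension of $K$ of degree $n\ge2$ with $g_F\le nh$, and $\mathfrak M$ is an effective divisor of $K$ of degree at most $h$. Then there is a place $v$ of $K$ outside the support of $\mathfrak M$ with*
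$$\deg v\le\tfrac32\log_qh+O(\log\log h)$$
*and a place of $F$ above $v$ that has ramification index $1$ and residue class degree greater than $1$. If $n=2$, there are both an inert place and a split place within this bound.*

**Theorem 3.** *Set $\kappa=J_Kq^{1-g_K}/(q-1)$. For quadratic extensions $F$ of $K$ with $g_F\to\infty$ we have, uniformly for $\Re(s)=1$,*
$$\frac{\zeta_K(2)}{(6^{1/3}+o(1))\,e^\gamma\kappa\log_qg_F}\le|L_F^*(q^{-s})|\le(6^{1/3}+o(1))\,e^\gamma\kappa\log_qg_F .$$
*In particular, these bounds hold for $q^{g_K-g_F}J_F/J_K=L^*_F(q^{-1})$.*

Here $6^{1/3}=1.817\ldots$. By class field theory, Theorems 1 and 2 give small generators for ray class groups.

**Corollary 1.** *Suppose $h\ge3$ and $\mathfrak M$ is an effective divisor of $K$ of degree at most $h$. The ray class group $C$ modulo $\mathfrak M$ is generated by places of degree at most $\frac32\log_qh+O(\log\log h)$. The quotient $C/pC$ is generated by places of degree at most $\log_qh+O(\sqrt{\log h\log\log h})$.*

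For polynomials we write $|D|=q^{\deg D}$.

**Corollary 2.** *Suppose $\chi$ is a non-principal Dirichlet character modulo $D\in\mathbb F_q[X]$. Then there is a monic irreducible $P\nmid D$ with $\chi(P)\ne1$ and*
$$|P|\le(\log|D|)^{3/2+o(1)}.$$
*If $p$ divides the order of $\chi$, the exponent $3/2$ may be replaced by $1$. Here $q$ is fixed, $\deg D\to\infty$, and the bounds are uniform in $\chi$.*

The Riemann hypothesis gives $2\log_qh+O(1)$ in place of each of the upper bounds in Theorems 1 and 2. For non-residues and generators over $\mathbb F_q[X]$ see Hsu [6] and Wan [17], and for the least non-split prime in a number field see Murty [13]. Theorem 3 with 2 in place of $6^{1/3}$ is due to Lumley [10, Proposition 1.4] in the setting of Dirichlet characters over $\mathbb F_q[X]$. She conjectures that the true constant is 1, and shows that it is no smaller (see also [5]). Weil's estimate has been extended to certain special polynomials of large degree, as in [8] and [18]. We know of no earlier improvement of these constants that holds for all quadratic extensions.

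Theorem 1 settles the order of the least inert place in characteristic two. We do not reach the expected coefficient 1 for quadratic extensions in odd characteristic, nor the expected constant 1 in Theorem 3.

The Riemann hypothesis is sharp if one looks at a single degree. For odd $q$ the extension $y^2=X^{q^a}+X$ of $\mathbb F_q(X)$ has genus $(q^a-1)/2$ and no inert place of degree $2a$. Our method therefore compares several degrees. For example, suppose $F$ is quadratic and let $\beta(m)$ be $q^{-m}$ times the absolute difference between the numbers of $\mathbb F_{q^m}$-points of the curves belonging to $F$ and $K$. Weil's estimate says nothing about $\beta(m)$ once $g_F>q^{m/2}$. We prove that
$$\beta(m)+\beta(m+t)+\beta(m+t')-\beta(m+t+t')\le2+o(1)$$
for all $t,t'\ge0$ when $g_F=o(q^{2m/3})$. This has the shape of the Bell inequality of [4].

The idea is easiest to see when $K=\mathbb F_q(X)$. The ring $\mathbb F_q[X]/(X^{q^m}-X)$ has a basis of monomials, whose exponents we regard as cyclic words of $m$ digits. Apart from an error of small rank, multiplication by a rational function of degree $h$ involves only about $\log_qh$ consecutive digits. The Frobenius automorphism of $F/K$ is a sum or product of rotations of such an operator. Now lengthen the word at $k$ positions, spaced so that no one of these operators involves them all. This gives an approximate identity among the Frobenius automorphisms for $2^k$ word lengths. If they are trivial for short words they must be nearly trivial for long words, and that contradicts Weil's theorem.

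Section 1 sets up digit expansions over any $K$. The linear disjointness used there comes from Bombieri's version [3] of Stepanov's method. Section 2 provides small bases and generators for $F$, and Section 3 constructs the operators just described. In Section 4 we prove our main estimates, Propositions 1, 2 and 3. The theorems are deduced in the final section.

We close the introduction with some standard facts (see [14] or [15]) and a lemma from linear algebra. Dimensions, ranks and tensor products are taken over $\mathbb F_q$. We write $\mathcal L(\mathfrak A)$ for the Riemann–Roch space of a divisor $\mathfrak A$ of $K$, and $\mathcal L_F(\mathfrak A)$ for that of its conorm in an extension $F$ of degree $n$. Then
$$\dim\mathcal L(\mathfrak A)\ge\deg\mathfrak A+1-g_K,\qquad\dim\mathcal L_F(\mathfrak A)\le\max\{0,\,n\deg\mathfrak A+1\}.\tag{0}$$
Let $N_m(F)$ be the sum of $\deg w$ over the places $w$ of $F$ with $\deg w\mid m$. Weil's theorem states that
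$$|N_m(F)-q^m-1|\le2g_Fq^{m/2}.\tag{1}$$

**Lemma 0.** *Let $\iota\colon U\to V$ be a linear map of finite dimensional spaces, and let $T$ and $\Phi$ be endomorphisms of $U$ and $V$. Set*
$$r=\dim\ker\iota+\dim\operatorname{coker}\iota+\operatorname{rank}(\iota T-\Phi\iota).$$
*Then $|\operatorname{rank}(T-c)-\operatorname{rank}(\Phi-c)|\le r$ for every scalar $c$. For every subspace $W\subseteq U$,*
$$|\dim(W+TW)-\dim(\iota W+\Phi\iota W)|\le r.$$

*Proof.* Composing with $\iota$ on the left lowers a rank by at most $\dim\ker\iota$. Composing on the right lowers it by at most $\dim\operatorname{coker}\iota$. Since $\iota(T-c)-(\Phi-c)\iota=\iota T-\Phi\iota$, the first inequality follows. For the second, compare the ranks of $(u,u')\mapsto\iota(u+Tu')$ and $(u,u')\mapsto\iota u+\Phi\iota u'$ on $W\oplus W$. ∎

## 1. Digits and Residue Rings

Fix once and for all a place $\infty$ of $K$. For real $x\ge0$ set
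$$\mathfrak P_x=\lfloor x/\deg\infty\rfloor\,\infty,\qquad A(x)=\mathcal L(\mathfrak P_x).$$
By (0) we have $x-O(1)\le\dim A(x)\le x+1$, and clearly $A(x)A(x')\subseteq A(x+x')$. For a positive integer $d$ set
$$E_d=A(q^d-1).$$
When $K=\mathbb F_q(X)$ and $\infty$ is the usual place, $E_d$ is spanned by the monomials whose exponents have at most $d$ digits in base $q$.

**Lemma 1.** *Let $d_1,\dots,d_r\ge b\ge1$ be integers with sum $S$. The linear map $\mu$ on $E_{d_1}\otimes\cdots\otimes E_{d_r}$ given by*
$$\mu(u_1\otimes\cdots\otimes u_r)=u_1\,u_2^{q^{d_1}}\cdots u_r^{q^{d_1+\cdots+d_{r-1}}}$$
*is injective, with image in $E_S$. The dimension of the image is at most $q^S$ and at least $q^S(1-O(rq^{-b}))$.*

*Proof.* The image lies in $E_S$ because $\sum_i(q^{d_i}-1)q^{d_1+\cdots+d_{i-1}}=q^S-1$. Given injectivity, the statement on dimensions follows from $q^d-O(1)\le\dim E_d\le q^d$.

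By induction it suffices to prove injectivity for $r=2$. Choose a place $P$ of $K\overline{\mathbb F}_q$ not above $\infty$. A non-zero element of $E_{d_1}\otimes\overline{\mathbb F}_q$ has fewer than $q^{d_1}$ zeros. So this space has a basis whose orders at $P$ are distinct integers in $[0,q^{d_1})$. The $\overline{\mathbb F}_q$-span of $\{u^{q^{d_1}}:u\in E_{d_2}\}$ has dimension $\dim E_{d_2}$ and consists of $q^{d_1}$-th powers. So it has a basis whose orders at $P$ are distinct multiples of $q^{d_1}$. The products of elements of these two bases have distinct orders at $P$, and hence are linearly independent. ∎

From now on $h\ge3$, and $\mathfrak M$ is an effective divisor with $\deg\mathfrak M\ll h$. For $m\ge1$ let $\mathfrak I_m$ be the sum of the places $v\ne\infty$ of $K$ with $\deg v\mid m$ and $v\notin\operatorname{Supp}(\mathfrak M)$. By (1),
$$\deg\mathfrak I_m=q^m+O(q^{m/2}+h).\tag{2}$$
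For an extension $F$ of degree $n\ge1$ define the residue ring
$$V_m(F)=\prod_{v\in\operatorname{Supp}(\mathfrak I_m)}\ \prod_{w\mid v}\mathcal O_w/\mathfrak p_w^{e(w)},$$
where $\mathcal O_w$ is the valuation ring, $\mathfrak p_w$ its maximal ideal and $e(w)$ the ramification index. This ring has dimension $n\deg\mathfrak I_m$. The subring $V_m(K)$ is a product of fields, and $u^{q^m}=u$ for all $u\in V_m(K)$.

Call an effective divisor $\mathfrak D$ of $K$ *admissible* if $\deg\mathfrak D\ll h$ and its support lies in $\operatorname{Supp}(\mathfrak M)\cup\{\infty\}$.

**Lemma 2.** *Suppose $\mathfrak D$ is admissible, $z_1,\dots,z_n\in\mathcal L_F(\mathfrak D)$ is a basis of $F$ over $K$, and $E$ is a subspace of $E_m$. Then the kernel and cokernel of the map $E^n\to V_m(F)$, $(u_i)\mapsto\sum u_iz_i$, have dimension*
$$\ll n\big(q^m-\dim E+q^{m/2}+h\big).$$

*Proof.* The kernel embeds in $\mathcal L_F(\mathfrak P_{q^m}+\mathfrak D-\mathfrak I_m)$, which has dimension $\ll n(q^{m/2}+h)$ by (0) and (2). The dimension of the cokernel exceeds that of the kernel by $n\deg\mathfrak I_m-n\dim E$. Now use (2) again. ∎

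## 2. Bases and Generators

In this section $F$ is an extension of degree $n\ge2$ with $g_F\le nh$.

**Lemma 3.** *There is a basis of $F$ over $K$ contained in $\mathcal L_F(\nu\infty)$, where $1\le\nu\ll h$.*

*Proof.* Let $\nu$ be the least positive integer with $n(\nu-1)\deg\infty\ge2g_F-1$. By the Riemann–Roch Theorem, $\mathcal L_F(\nu\infty)/\mathcal L_F((\nu-1)\infty)$ has dimension $n\deg\infty$. Let $\pi\in K$ be a prime element at $\infty$, and let $\mathcal O'$ be the integral closure of $\mathcal O_\infty$ in $F$, a free module of rank $n$. The quotient above embeds in $\pi^{-\nu}\mathcal O'/\pi^{1-\nu}\mathcal O'$, which has the same dimension. By Nakayama's Lemma, $\mathcal L_F(\nu\infty)$ generates the module $\pi^{-\nu}\mathcal O'$, and so it spans $F$ over $K$. ∎

We say we are in the *additive case* if $F$ is cyclic of degree $p$, and in the *multiplicative case* if $F$ is quadratic and $q$ is odd. Every quadratic extension falls under one of these.

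**Lemma 4.** *We have $F=K(y)$ with $y^p-y=\omega$ in the additive case, and with $y^2=\omega$ in the multiplicative case, where $\omega\in K$ has a polar divisor $(\omega)_\infty$ of degree $\ll h$.*

*Proof.* Let $\sigma$ generate the Galois group, which preserves $\mathcal L_F(\nu\infty)$. In the additive case choose $z$ from the basis of Lemma 3 with $\operatorname{Tr}z\ne0$, and set
$$y=-(\operatorname{Tr}z)^{-1}\sum_{i=0}^{p-1}i\,\sigma^i(z).$$
Then $\sigma y=y+1$. In the multiplicative case choose $z\notin K$ from that basis and set $y=z-\sigma z$. In either case $y$ is a quotient of two elements of $\mathcal L_F(\nu\infty)$, so its polar divisor has degree $\ll h$. The same is then true of $\omega$. ∎

In these two cases we enlarge $\mathfrak M$ so that its support contains the zeros and poles of $\omega$. Then $(\omega)_\infty$ is admissible, and every place in the support of $\mathfrak I_m$ is unramified in $F$. For $l\ge1$ define
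$$f_l=\begin{cases}y^{q^l}-y=\omega+\omega^p+\cdots+\omega^{q^l/p}&\text{in the additive case,}\\ y^{q^l-1}=\omega^{(q^l-1)/2}&\text{in the multiplicative case.}\end{cases}$$
This is a non-zero element of $\mathcal L(q^l(\omega)_\infty)$, and
$$f_{l+l'}=\begin{cases}f_l+f_{l'}^{q^l}&\text{in the additive case,}\\ f_l\cdot f_{l'}^{q^l}&\text{in the multiplicative case.}\end{cases}\tag{3}$$

Let $v\in\operatorname{Supp}(\mathfrak I_m)$ have Frobenius automorphism $\sigma_v$. The residue $f_m(v)$ is $\sigma_v^{m/\deg v}(y)-y\in\mathbb F_p$ in the additive case. It is $\chi(F/v)^{m/\deg v}$ in the multiplicative case.

## 3. Local Operators

Fix integers $k\ge2$, $m$ and $b$ with $1\le b\le m/(2k)$, and integers $t_1,\dots,t_k\ge0$. Subscripts $j$ are read modulo $k$. Set
$$\eta=kq^{-b}+hq^{\,b+m/k-m}.\tag{4}$$
No implicit constant below depends on these parameters.

Choose integers $a_j$ such that each $a_j+b$ is $\lfloor m/k\rfloor$ or $\lceil m/k\rceil$, and $\sum_j(a_j+b)=m$. Note that $a_j\ge b$. For $\epsilon\in\{0,1\}^k$ set
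$$r_j=b+\epsilon_jt_j,\qquad l_j=a_j+r_j,\qquad m(\epsilon)=\sum_jl_j=m+\sum_j\epsilon_jt_j,$$
$$U(\epsilon)=\bigotimes_{j=1}^k\big(E_{a_j}\otimes E_{r_j}\big).$$
By Lemma 1, $\dim U(\epsilon)=q^{m(\epsilon)}(1-O(\eta))$.

Let $\mu_j\colon U(\epsilon)\to E_{m(\epsilon)}$ be the map of Lemma 1, with the factors taken in the cyclic order that begins with $E_{a_j}$ and ends with $E_{r_{j-1}}$. Since the $q^{m(\epsilon)}$-th power map is the identity on $V_{m(\epsilon)}(K)$, we have
$$\mu_{j+1}(u)^{q^{l_j}}=\mu_j(u)\quad\text{in }V_{m(\epsilon)}(K)\tag{5}$$
for all $u\in U(\epsilon)$. Indeed, both sides are linear in $u$, and on a pure tensor they differ only in that the two factors with subscript $j$ are raised to an extra power $q^{m(\epsilon)}$ on the left.

**Lemma 5.** *Let $F$ be an extension of degree $n\ge1$ and let $\mathfrak D$ be admissible. Suppose $z_1,\dots,z_n\in\mathcal L_F(\mathfrak D)$ is a basis of $F$ over $K$, and that for each $l\ge1$ we are given a basis $z_1^{[l]},\dots,z_n^{[l]}\in\mathcal L_F(q^l\mathfrak D)$. Then there are automorphisms $T_j(\epsilon)$ of $U(\epsilon)^n=\mathbb F_q^n\otimes U(\epsilon)$ with the following two properties.*

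*i) $T_j(\epsilon)$ is the tensor product of the identity on $E_{r_{j-1}}$ with an automorphism of the remaining factors that does not depend on $\epsilon_{j-1}$.*

*ii) For all $u=(u_i)$ in a subspace of codimension $\ll\eta nq^{m(\epsilon)}$,*
$$\sum_i\mu_j\big((T_j(\epsilon)u)_i\big)z_i=\sum_i\mu_j(u_i)\,z_i^{[l_j]}.$$

*Proof.* Let $U'$ be the product of all the factors of $U(\epsilon)$ except $E_{r_{j-1}}$, in the order used for $\mu_j$. Set $S=m(\epsilon)-r_{j-1}$ and $E=\mu(U')\subseteq E_S$. The two spaces
$$\sum_iEz_i\qquad\text{and}\qquad\sum_iEz_i^{[l_j]}$$
each have dimension $n\dim E$. Both lie in $\mathcal L_F(\mathfrak P_{q^S-1}+q^{l_j}\mathfrak D)$, whose dimension is at most $n(q^S+q^{l_j}\deg\mathfrak D)$ by (0). By Lemma 1, the codimension of their intersection in either of them is
$$\ll nq^S\big(kq^{-b}+hq^{l_j-S}\big).$$
This is $\ll\eta nq^S$, because
$$S-l_j=\sum_{i\ne j}l_i-r_{j-1}\ge m-(a_j+b)-b\ge m-m/k-b-1.$$

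Let $Z$ be the space of those $u\in(U')^n$ for which $\sum\mu(u_i)z_i^{[l_j]}$ lies in the intersection. The equation
$$\sum_i\mu\big((T'u)_i\big)z_i=\sum_i\mu(u_i)z_i^{[l_j]}$$
defines an injective linear map $T'\colon Z\to(U')^n$. Extend it to an automorphism of $(U')^n$. Nothing in this construction involves $\epsilon_{j-1}$, so we may choose $T'$ independently of $\epsilon_{j-1}$. Set $T_j(\epsilon)=T'\otimes1$.

We have $\mu_j(u\otimes u')=\mu(u)\,(u')^{q^S}$ for $u\in U'$ and $u'\in E_{r_{j-1}}$. Hence ii) holds on $Z\otimes E_{r_{j-1}}$, which has codimension $\ll\eta nq^Sq^{r_{j-1}}=\eta nq^{m(\epsilon)}$. ∎

In the situation of Lemma 5, define
$$\iota_j\colon U(\epsilon)^n\to V_{m(\epsilon)}(F),\qquad\iota_j(u)=\sum_i\mu_j(u_i)z_i.$$
Both $q^{-m(\epsilon)/2}$ and $hq^{-m(\epsilon)}$ are at most $\eta$. So Lemmas 1 and 2 give
$$\dim\ker\iota_j+\dim\operatorname{coker}\iota_j\ll\eta nq^{m(\epsilon)}.\tag{6}$$
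For two linear maps from $U(\epsilon)^n$ to $V_{m(\epsilon)}(F)$, the symbol $\approx$ will mean that their difference has rank $\ll\eta nq^{m(\epsilon)}$. This relation is preserved by composition with any endomorphism on either side.

To compare different values of $\epsilon$ we put all the operators on one space. Set
$$\mathbf U=\mathbb F_q^n\otimes\bigotimes_{j=1}^k\big(E_{a_j}\otimes E_b\otimes E_{b+t_j}\big).$$
Identify $E_{r_j}$ with the factor $E_b$ when $\epsilon_j=0$, and with the factor $E_{b+t_j}$ when $\epsilon_j=1$. An endomorphism of $U(\epsilon)^n$ then acts on $\mathbf U$, as the identity on the $k$ unused factors. By property i),
$$\text{the automorphism }T_j(\epsilon)\text{ of }\mathbf U\text{ does not depend on }\epsilon_{j-1}.\tag{7}$$

Write $\|T\|$ for the rank of an endomorphism divided by the dimension of the space on which it acts. This is subadditive, and it is unchanged by multiplication on either side by an automorphism. It is also unchanged on passing from $U(\epsilon)^n$ to $\mathbf U$. For an endomorphism $T$ of $U(\epsilon)^n$ we have $\operatorname{rank}T=nq^{m(\epsilon)}(\|T\|+O(\eta))$.

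## 4. The Main Estimates

Let $F$ be an extension of degree $n\ge2$ with $g_F\le nh$. We measure the behavior of the places of degree dividing $m$ in three ways. In the additive case, set
$$\alpha(m)=q^{-m}\min_{c\in\mathbb F_p}\ \sum_{\substack{v\in\operatorname{Supp}(\mathfrak I_m)\\ f_m(v)\ne c}}\deg v .$$
The sum here is the rank of multiplication by $f_m-c$ on $V_m(K)$. When $F$ is quadratic, set
$$\beta(m)=q^{-m}|N_m(F)-N_m(K)|.$$
For arbitrary $F$, let $\varphi$ be the $q$-th power map on $V_m(F)$, and set
$$\rho(m)=\frac{\operatorname{rank}(\varphi^m-1)}{nq^m}.$$

**Proposition 1.** *In the additive case, for all integers $k\ge2$, $1\le b\le m/(2k)$ and $t\ge0$,*
$$\alpha(m+kt)\le\sum_{i=0}^{k-1}\binom ki\alpha(m+it)+O(k2^k\eta),$$
*where $\eta$ is given by (4).*

**Proposition 2.** *If $F$ is quadratic, then for all integers $1\le b\le m/6$ and $t,t'\ge0$,*
$$\beta(m)+\beta(m+t)+\beta(m+t')-\beta(m+t+t')\le2+O\big(q^{-b}+hq^{b-2m/3}\big).$$

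**Proposition 3.** *For all integers $1\le b\le m/6$ and $t\ge0$,*
$$\rho(m+3t)\le\rho(m)+3\rho(m+t)+3\rho(m+2t)+O\big(q^{-b}+hq^{b-2m/3}\big).$$

The first two proofs begin in the same way. Apply Lemma 5 to the trivial extension $K/K$, with $z_1=1$, $z_1^{[l]}=f_l$ and $\mathfrak D=(\omega)_\infty$. Property ii) gives $\iota_jT_j(\epsilon)\approx f_{l_j}\iota_j$. Compose this with the $q^{l_1+\cdots+l_{j-1}}$-th power map on $V_{m(\epsilon)}(K)$ and use (5). We get
$$\iota_1T_j(\epsilon)\approx f_{l_j}^{\,q^{l_1+\cdots+l_{j-1}}}\,\iota_1\qquad(1\le j\le k).\tag{8}$$
By (3), the $k$ multipliers on the right have sum $f_{m(\epsilon)}$ in the additive case, and product $f_{m(\epsilon)}$ in the multiplicative case.

*Proof of Proposition 1.* Take every $t_j=t$ and set $T(\epsilon)=\sum_jT_j(\epsilon)$. By (8), the map $\iota_1T(\epsilon)-f_{m(\epsilon)}\iota_1$ has rank $\ll k\eta q^{m(\epsilon)}$. By (6) and Lemma 0 there are constants $c(\epsilon)\in\mathbb F_p$ with
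$$\|T(\epsilon)-c(\epsilon)\|=\min_{c\in\mathbb F_p}\|T(\epsilon)-c\|=\alpha(m(\epsilon))+O(k\eta).$$
By (7) we have the identity
$$\sum_{\epsilon}(-1)^{\epsilon_1+\cdots+\epsilon_k}\,T(\epsilon)=0$$
on $\mathbf U$. Thus $T(1,\dots,1)$ differs by a scalar in $\mathbb F_p$ from a signed sum of the other $2^k-1$ operators $T(\epsilon)-c(\epsilon)$. The proposition follows by subadditivity. ∎

*Proof of Proposition 2.* Take $k=3$ and $(t_1,t_2,t_3)=(t,t',0)$, and consider only the four $\epsilon$ with $\epsilon_3=0$. Set
$$T(\epsilon)=\begin{cases}T_1(\epsilon)+T_2(\epsilon)+T_3(\epsilon)&\text{if $q$ is even,}\\ T_2(\epsilon)\,T_3(\epsilon)\,T_1(\epsilon)&\text{if $q$ is odd.}\end{cases}$$
By (8), $\iota_1T(\epsilon)\approx f_{m(\epsilon)}\iota_1$.

Let $W\subseteq U(\epsilon)$ and $\mathbf W\subseteq\mathbf U$ be the subspaces obtained by replacing the factor $E_{r_3}=E_b$ with its subspace $A(q^b/2)$. The space $\mathbf W$ is the same for all four $\epsilon$. Set
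$$\Delta(\epsilon)=\frac{\dim(\mathbf W+T(\epsilon)\mathbf W)-\dim\mathbf W}{\dim\mathbf U}=\frac{\dim(W+T(\epsilon)W)-\dim W}{\dim U(\epsilon)}.$$
We claim that
$$\Delta(\epsilon)=\tfrac12\big(1-\beta(m(\epsilon))\big)+O(\eta).\tag{9}$$

Fix $\epsilon$ and write $Q=q^{m(\epsilon)}$. Decompose $\mathfrak I_{m(\epsilon)}=\mathfrak I^++\mathfrak I^-$ according to the sign of $\chi(F/v)^{m(\epsilon)/\deg v}$, and decompose $V_{m(\epsilon)}(K)=V^+\oplus V^-$ correspondingly. A place $v$ in $\mathfrak I^+$ contributes $2\deg v$ to $N_{m(\epsilon)}(F)$, and a place in $\mathfrak I^-$ contributes nothing. The places we have omitted contribute $O(h)$. Hence
$$\deg\mathfrak I^++\deg\mathfrak I^-=Q+O(\eta Q),\qquad|\deg\mathfrak I^+-\deg\mathfrak I^-|=\beta(m(\epsilon))Q+O(\eta Q).\tag{10}$$
The element $f_{m(\epsilon)}$ acts on $V^+$ and $V^-$ by two distinct scalars in $\mathbb F_q$. Therefore
$$\iota_1W+f_{m(\epsilon)}\iota_1W=W^+\oplus W^-,$$
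where $W^\pm$ is the projection of $\iota_1W$ to $V^\pm$.

We have $\dim W=Q/2+O(\eta Q)$. Since $E_{r_3}$ is the last factor in the order used for $\mu_1$, we also have $\mu_1(W)\subseteq A(x)$ with $x=Q/2+Qq^{-b}$. The kernel of $W\to W^\pm$ thus embeds in $\mathcal L(\mathfrak P_x-\mathfrak I^\pm)$. By (0), and the trivial bounds $\dim W^\pm\le\dim W$ and $\dim W^\pm\le\deg\mathfrak I^\pm$, we get
$$\dim W^\pm=\min\{Q/2,\deg\mathfrak I^\pm\}+O(\eta Q).$$
Together with (10) this gives
$$\dim W^++\dim W^-=\tfrac12Q+\tfrac12\big(1-\beta(m(\epsilon))\big)Q+O(\eta Q).$$
Now (9) follows from (6) and Lemma 0.

We write $\Delta(\epsilon_1,\epsilon_2)$ for $\Delta(\epsilon)$. By (9), it remains to show that
$$\Delta(1,1)\le\Delta(0,0)+\Delta(1,0)+\Delta(0,1).\tag{11}$$
By property i) of Lemma 5, $T_1(\epsilon)\mathbf W=\mathbf W$. By (7), $T_2(\epsilon)$ depends only on $\epsilon_2$ and $T_3(\epsilon)$ depends only on $\epsilon_1$.

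Suppose $q$ is even. Then $\Delta(\epsilon)\dim\mathbf U$ is the rank of the map $\mathbf W\to\mathbf U/\mathbf W$ induced by $T_2(\epsilon)+T_3(\epsilon)$. The alternating sum of these four maps is zero, which gives (11).

Suppose $q$ is odd. On the subspaces of $\mathbf U$ of a given dimension, $d(Y,Y')=\dim(Y+Y')-\dim Y$ is a metric that is invariant under automorphisms. We have
$$\Delta(\epsilon)\dim\mathbf U=d\big(\mathbf W,\,T_2(\epsilon)T_3(\epsilon)\mathbf W\big)=d\big(T_2(\epsilon)^{-1}\mathbf W,\,T_3(\epsilon)\mathbf W\big).$$
The first subspace on the right depends only on $\epsilon_2$, and the second only on $\epsilon_1$. So (11) is the triangle inequality for a quadrilateral. ∎

*Proof of Proposition 3.* Take $k=3$ and every $t_j=t$. Apply Lemma 5 to $F$, with the basis $z_i$ of Lemma 3, $\mathfrak D=\nu\infty$ and $z_i^{[l]}=z_i^{q^l}$. The latter form a basis because $F/K$ is separable. Property ii) and (5) give $\iota_jT_j(\epsilon)\approx\varphi^{l_j}\iota_{j+1}$. Hence, omitting $\epsilon$ from the operators,
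$$\iota_1T_1T_2T_3\approx\varphi^{l_1}\iota_2T_2T_3\approx\varphi^{l_1+l_2}\iota_3T_3\approx\varphi^{m(\epsilon)}\iota_1.$$
Set $\delta(\epsilon)=\|T_1T_2T_3-1\|$. By (6) and Lemma 0, $\delta(\epsilon)=\rho(m(\epsilon))+O(\eta)$. So it suffices to show that $\delta(1,1,1)$ is at most the sum of the other seven values of $\delta$.

By (7) we may write the three automorphisms of $\mathbf U$ as $T_1(\epsilon_1,\epsilon_2)$, $T_2(\epsilon_2,\epsilon_3)$ and $T_3(\epsilon_3,\epsilon_1)$. For $i,j\in\{0,1\}$ set
$$D(i,j)=\|T_2(j,1)T_3(1,i)-T_2(j,0)T_3(0,i)\|.$$
Since $\delta(i,j,\epsilon_3)=\|T_2(j,\epsilon_3)T_3(\epsilon_3,i)-T_1(i,j)^{-1}\|$, we have
$$D(i,j)\le\delta(i,j,0)+\delta(i,j,1),\qquad\delta(1,1,1)\le\delta(1,1,0)+D(1,1).\tag{12}$$
On the other hand,
$$D(i,j)=\|T_2(j,0)^{-1}T_2(j,1)-T_3(0,i)T_3(1,i)^{-1}\|$$
is the distance between an operator depending only on $j$ and one depending only on $i$. Therefore $D(1,1)\le D(0,0)+D(1,0)+D(0,1)$. Combining this with (12) completes the proof. ∎

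We remark that the operators belonging to different $\epsilon$ need not commute. This is harmless for a sum of any number of terms, but for products our argument handles only three factors. That is the source of the difference between Theorems 1 and 2.

## 5. Proofs of Theorems 1, 2 and 3

We keep the notation of Section 4. The first lemma records what the Riemann hypothesis says for large $m$. The second records what happens for small $m$ if the theorems fail. Each statement about $\alpha$ or $\beta$ is made only in the case where that function is defined.

**Lemma 6.** *For all $m\ge1$,*
$$\alpha(m)\ge\tfrac12-O(hq^{-m/2}),\qquad\beta(m)\ll hq^{-m/2},\qquad\rho(m)\ge\tfrac14-O(hq^{-m/2}).$$

*Proof.* Let $\psi$ be a non-trivial character of $\mathbb F_p$, which we identify with the Galois group in the additive case. The Artin $L$-function of $\psi$ is a polynomial dividing $L_F$. So the Riemann hypothesis gives
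$$\sum_{v\in\operatorname{Supp}(\mathfrak I_m)}\psi(f_m(v))\deg v\ll hq^{m/2}.$$
The absolute value of this sum is at least $\deg\mathfrak I_m-2\alpha(m)q^m$, and the first estimate follows from (2). The second is immediate from (1).

By Hensel's Lemma, the fixed points of $\varphi^m$ on $\mathcal O_w/\mathfrak p_w^{e(w)}$ form a space of dimension $\gcd(\deg w,m)$. This is at most $\frac12\deg w$ unless $\deg w\mid m$. Hence the fixed space of $\varphi^m$ on $V_m(F)$ has dimension at most $\frac12(n\deg\mathfrak I_m+N_m(F))$. By (1) and (2),
$$\operatorname{rank}(\varphi^m-1)\ge\tfrac12(n-1)q^m-O(nhq^{m/2}),$$
which gives the third estimate. ∎

**Lemma 7.** *i) In the additive or multiplicative case, suppose all the places of degree $m$ in $\operatorname{Supp}(\mathfrak I_m)$ have the same Frobenius automorphism. Then $\alpha(m)\ll q^{-m/2}$ and $|1-\beta(m)|\ll q^{-m/2}+hq^{-m}$.*

*ii) Suppose every place $w$ of $F$ above $\operatorname{Supp}(\mathfrak I_m)$ with $e(w)=1$ has residue class degree $1$. Then $\rho(m)\ll hq^{-m}$.*

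*Proof.* The places of $K$ whose degree is a proper divisor of $m$ have total degree $\ll q^{m/2}$. Together with (2), this proves i).

In ii), $\varphi^m$ is the identity on each factor of $V_m(F)$ with $e(w)=1$. The other factors have total dimension
$$\sum_{e(w)>1}e(w)\deg w\le2\sum_w(e(w)-1)\deg w\le2\big(2g_F-2-n(2g_K-2)\big)\ll nh$$
by Dedekind's different theorem and the Hurwitz genus formula. ∎

For the proofs of Theorems 1 and 2 set $\lambda=\lceil\log_qh\rceil$. Increasing $h$ only weakens the hypotheses, so we may assume that $\lambda$ exceeds any given constant depending on $K$.

*Proof of Theorem 1.* Set
$$B=208\lambda\log\lambda,\qquad\tau_0=200\sqrt{\lambda\log\lambda}.$$
Suppose that the hypothesis of Lemma 7 i) holds for every $m\le\lambda+\tau_0$. We will show by induction that
$$\alpha(\lambda+\tau)\le e^{-B/\tau}\qquad\text{for all integers $\tau$ with }\tau_0/2\le\tau\le2\lambda.\tag{13}$$
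For $\tau=2\lambda$ this reads $\alpha(3\lambda)\le\lambda^{-104}$, which contradicts Lemma 6. The first part of the theorem then follows.

If $\tau\le\tau_0$, then (13) follows from Lemma 7, since $B/\tau\ll\sqrt{\lambda\log\lambda}$. Suppose $\tau>\tau_0$. We apply Proposition 1 with
$$k=\lceil24\lambda/\tau\rceil,\qquad t=\lfloor\tau/(2k)\rfloor,\qquad m=\lambda+\tau-kt,\qquad b=\lfloor m/(2k)\rfloor.$$
Then $12\le k\le26\lambda/\tau$ and $\lambda+\tau/2\le m\le3\lambda$. It follows that
$$t\ge\frac{\tau}{4k}\ge\frac{\tau^2}{104\lambda},\qquad\frac mk\le\frac\tau8,\qquad1\le\frac\tau{52}-1\le b\le\frac\tau{16}.$$
In particular $hq^{b+m/k-m}\le q^{-\tau/4}$. So the error term in Proposition 1 is
$$\ll k^22^kq^{-\tau/52}\ll e^k\,2^{-\tau/52}.$$
Since $k\le B/\tau\le208\tau/200^2$, this is
$$\ll e^{-B/\tau}\exp\Big(\frac{416\,\tau}{200^2}-\frac{\tau\log2}{52}\Big)\le e^{-B/\tau}e^{-\tau/400}.$$
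Thus the error term is at most $\frac12e^{-B/\tau}$ when $\lambda$ is large.

For $1\le i\le k$ we have $\tau/2\le\tau-it<\tau$, so the induction hypothesis gives
$$\alpha(\lambda+\tau-it)\le e^{-B/(\tau-it)}\le e^{-B/\tau}e^{-Bit/\tau^2}\le e^{-B/\tau}\lambda^{-2i}.$$
Since $k\le\lambda$, the sum in Proposition 1 is at most
$$e^{-B/\tau}\big((1+\lambda^{-2})^k-1\big)\le\tfrac12e^{-B/\tau}.$$
This proves (13).

For the last part of the theorem, let $M$ be a large integer and let $R$ be the number of places of $K$ of degree at most $M$. Then $R\asymp q^M/M$. Choose a place $v_0$ of degree $R+g_K+1$, which is greater than $M$. By (0), $\dim\mathcal L(v_0)\ge R+2$. Consider the conditions on $\omega\in\mathcal L(v_0)$ that the trace of $\omega(v)$ to $\mathbb F_p$ vanish for every $v$ of degree at most $M$. These are $R$ linear conditions over $\mathbb F_p$, so they have at least $q^2$ solutions, and hence a non-constant one.

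This $\omega$ has a simple pole at $v_0$ and no other pole. By [15, Proposition 3.7.8], the equation $y^p-y=\omega$ defines a cyclic extension $F$ of degree $p$ with
$$2g_F-2=p(2g_K-2)+2(p-1)\deg v_0.$$
Every place of degree at most $M$ splits completely in $F$. Since $g_F\asymp q^M/M$, we have $M=\log_qg_F+\log_q\log g_F+O(1)$. ∎

*Proof of Theorem 2.* Set $b=\lceil7\log_q\lambda\rceil$ and $m_0=\lceil3\lambda/2\rceil+3b$. For all $m\ge m_0$ we have $b\le m/6$ and
$$q^{-b}+hq^{b-2m/3}\ll\lambda^{-7}.$$
Suppose there is no place $v$ of the required kind with $\deg v\le m_0+2$. By Lemma 7 ii) there is a $\theta\ll\lambda^{-7}$ that bounds $\rho(m_0)$, $\rho(m_0+1)$ and $\rho(m_0+2)$, and also bounds the error term in Proposition 3 for every $m\ge m_0$. We claim that
$$\rho(m_0+\tau)\le8\theta(\tau-2)^6\qquad\text{for all integers }\tau\ge3.\tag{14}$$

Apply Proposition 3 with $t=\lfloor\tau/3\rfloor$ and $m=m_0+\tau-3t$. The right side consists of the error term and seven terms $\rho(m_0+\tau')$, counted with multiplicity, where $\tau'\ge0$ and $\tau'-2\le\frac23(\tau-2)$. If $\tau'\le2$, such a term is at most $\theta$. Otherwise, by induction, it is at most $8(2/3)^6\theta(\tau-2)^6$. Since $8(2/3)^6<1$, each of the eight terms is at most $\theta(\tau-2)^6$. This proves (14).

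Taking $m_0+\tau=3\lambda$ gives $\rho(3\lambda)\ll1/\lambda$, which contradicts Lemma 6. As $m_0=\frac32\log_qh+O(\log\log h)$, the first statement follows.

Now let $n=2$ and set $\rho^*(m)=1-\beta(m)$. Proposition 2, with $m+t$ in place of $m$ and $t'=t$, gives
$$\rho^*(m+3t)\le\rho^*(m+t)+2\rho^*(m+2t)+O(\lambda^{-7})\qquad(m\ge m_0).$$
Suppose that, among the places outside $\operatorname{Supp}(\mathfrak M)$ of degree at most $m_0+2$, either none is split or none is inert. By Lemma 7 i), $|\rho^*(m)|\ll\lambda^{-7}$ for $m_0\le m\le m_0+2$. The induction above now gives $\rho^*(3\lambda)\le O(1/\lambda)$, which again contradicts Lemma 6. ∎

*Proof of Theorem 3.* Take $h=g_F$ and $u=q^{-s}$, so that $|u|=1/q$. By (1),
$$\log L_F^*(u)=\sum_{m\ge1}\frac{N_m(F)-N_m(K)}{m}\,u^m,\tag{15}$$
and the $m$-th term has absolute value $\beta(m)/m$. Fix $0<\delta<1/4$ and set
$$Y=2(1+\delta)\log_qh,\qquad M=\lfloor3Y/4\rfloor,\qquad\Lambda=\log(4/3).$$
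We first show that
$$\sum_{m>M}\frac{\beta(m)}m\le\frac{2\Lambda}3+o(1).\tag{16}$$

For $0\le\xi\le\Lambda/3$ set
$$x_0=Ye^{-\xi-2\Lambda/3},\qquad x_1=Ye^{\xi-2\Lambda/3},\qquad x_2=Ye^{-\xi}.$$
Then $3Y/4\le x_0\le x_1\le x_2\le Y$. Since $e^{-2\Lambda/3}\ge1/2$, we also have
$$x_1+x_2-x_0=Y\big(e^{-\xi}+2e^{-2\Lambda/3}\sinh\xi\big)\ge Y\cosh\xi\ge Y.$$
Apply Proposition 2 with $m=\lfloor x_0\rfloor$, $m+t=\lfloor x_1\rfloor$, $m+t'=\lfloor x_2\rfloor$ and $b=\lfloor\frac\delta2\log_qh\rfloor$. The error term is $\ll h^{-\delta/2}$. Since $m+t+t'\ge Y-2$, Lemma 6 gives $\beta(m+t+t')\ll h^{-\delta}$. Thus
$$\beta(\lfloor x_0\rfloor)+\beta(\lfloor x_1\rfloor)+\beta(\lfloor x_2\rfloor)\le2+o(1)$$
uniformly in $\xi$.

As $\xi$ varies, the three points sweep out three adjacent intervals whose union is $[3Y/4,Y]$, and $|dx_i|/x_i=d\xi$. Integrating over $\xi$ yields
$$\int_{3Y/4}^Y\beta(\lfloor x\rfloor)\,\frac{dx}x\le\frac{2\Lambda}3+o(1).$$
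Since $\beta(m)\ll1$, this integral is $\sum_{M<m\le Y}\beta(m)/m+o(1)$. The terms with $m>Y$ contribute $o(1)$ by Lemma 6. This proves (16).

The sum of the first $M$ terms of (15) differs by $o(1)$ from
$$-\sum_{\deg v\le M}\log\big(1-\chi(F/v)u^{\deg v}\big),$$
because the difference involves only squares and higher powers of places, of degree greater than $M$. In the same way,
$$-\sum_{\deg v\le M}\log(1-q^{-\deg v})=\sum_{m\le M}\frac{N_m(K)}{mq^m}+o(1)=\log M+\gamma+\log\kappa+o(1).$$
Here we have used
$$\exp\sum_{m\ge1}\frac{N_m(K)-q^m}{mq^m}=\frac{L_K(q^{-1})}{1-q^{-1}}=\kappa.$$
It follows that
$$\prod_{\deg v\le M}(1-q^{-\deg v})^{-1}\sim e^\gamma\kappa M,\qquad\prod_{\deg v\le M}(1+q^{-\deg v})\sim\frac{e^\gamma\kappa M}{\zeta_K(2)}.$$
Combining these with (15) and (16), we see that both $|L_F^*(u)|$ and $\zeta_K(2)/|L_F^*(u)|$ are at most
$$(1+o(1))\,e^\gamma\kappa M\,(4/3)^{2/3}.$$
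Finally, $M\le\frac32(1+\delta)\log_qh$ and $\frac32(4/3)^{2/3}=6^{1/3}$. Since $\delta$ is arbitrary, the theorem follows. ∎

*Proof of Corollaries 1 and 2.* The group $C$ is finitely generated. Suppose the places outside $\operatorname{Supp}(\mathfrak M)$ within the stated bound generate a proper subgroup of $C$, or of $C/pC$. Then they lie in a subgroup of $C$ of prime index $\ell$, with $\ell=p$ in the second case. By class field theory they all split completely in a cyclic field extension $F/K$ of degree $\ell$ whose conductor is at most $\mathfrak M$.

By (1) there are places outside $\operatorname{Supp}(\mathfrak M)$ of every degree greater than $\log_qh+O(1)$. In particular our places include two of consecutive degrees, so $F$ is not a constant field extension. The conductor-discriminant formula now gives
$$2g_F-2\le\ell(2g_K-2)+(\ell-1)h,$$
so that $g_F\ll\ell h$. If the implicit constants in Corollary 1 are large enough, this contradicts Theorem 2, or Theorem 1 in the second case, applied with a constant multiple of $h$. This proves Corollary 1.

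For Corollary 2, take $K=\mathbb F_q(X)$ and let $\mathfrak M$ be the sum of the divisor of zeros of $D$ and the pole of $X$. The ray class group is $(\mathbb F_q[X]/D)^\times\times\mathbb Z$, where a monic irreducible polynomial is sent to its residue class and its degree. So $\chi$ is a non-trivial character of this group, and it cannot be trivial on a set of generators. If $p$ divides the order of $\chi$, then some power of $\chi$ is a non-trivial character of $C/pC$. Both statements therefore follow from Corollary 1. ∎
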